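\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cl}{c\ell}
\newcommand{\tcl}{\widetilde{c\ell}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pol}{\operatorname{Pol}}

\begin{document}

\title[Gysin coherence and the Hodge index theorem]{Uniqueness of Gysin Coherent Characteristic Classes and the Hodge Index Theorem for $L$-Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every smooth projective ambient variety, a Gysin coherent characteristic class is determined up to numerical equivalence by its genus alone. Banagl and Wrazidlo had obtained uniqueness in Grassmannians, under an additional hypothesis. Numerical equivalence cannot in general be replaced by equality, and we identify the obstruction. For the two classes that motivated the theory we prove equality nevertheless: the Goresky-MacPherson $L$-class of every compact pure-dimensional complex variety is its intersection Hirzebruch class $IT_{1*}$, as conjectured by Cappell-Shaneson and Brasselet-Sch\"urmann-Yokura.
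\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine how much of a characteristic class of singular varieties is fixed by Gysin coherence, and we solve the comparison problem that motivated this notion.

A Gysin coherent characteristic class $\cl=(\cl^*,\cl_*)$ attaches a class $\cl_*(i)\in H_*(W)$ to each inclusion $i\colon X\to W$ of a compact subvariety in a smooth variety. Under transverse intersection with a smooth subvariety $f\colon M\to W$, it obeys a restriction formula with correction factor $\cl^*(f)$ (see Definition \ref{def}). Its degree $|\cl_*|(i)$ is called the genus. Banagl and Wrazidlo \cite{BW} proved that $\cl^*$ and the genus together determine $\cl_*(i)$ when $X$ is irreducible and $W$ is a Grassmannian. We remove both the hypothesis on $\cl^*$ and the restriction to Grassmannians.

\begin{thm}[Uniqueness Theorem]\label{A}
Let $\cl$ and $\tcl$ be Gysin coherent characteristic classes with the same genus. Let $i\colon X\to W$ be the inclusion of a compact irreducible subvariety in a smooth projective variety. Then $\cl_*(i)-\tcl_*(i)$ is concentrated in even degrees and is annihilated by every algebraic cohomology class of $W$.
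\end{thm}

\begin{cor}
If the even cohomology of $W$ is algebraic, then $\cl_*(i)=\tcl_*(i)$.
\end{cor}

This covers all flag varieties $G/P$, all smooth projective toric varieties, and all smooth complete intersections of odd dimension in projective space.

One would like to have equality for every $W$, but this is false. Call a class $\omega\in H^{\mathrm{even}}(W)$ \emph{null} if, for every $k\ge1$, the class $\omega^{\times k}$ vanishes on all algebraic cycles of $W^k$.

\begin{thm}\label{B}
Let $\cl$ be given by the Chern-Mather class or by the Goresky-MacPherson $L$-class, and let $W$ be a connected smooth projective variety. The following are equivalent:
\begin{enumerate}
\item[(a)] $W$ has no nonzero null class.
\item[(b)] Every Gysin coherent class $\tcl$ with the same genus as $\cl$ satisfies $\tcl_*(i)=\cl_*(i)$ for all irreducible closed subvarieties $i\colon X\to W\times\PP^2$.
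\end{enumerate}
If (a) fails, then (b) fails for a class with $\tcl^*=\cl^*$. This happens for the square of an elliptic curve without complex multiplication.
\end{thm}

Gysin coherence was devised with a view to the conjectural equality of the $L$-class and the Hodge-theoretic class $IT_{1*}$ \cite[Remark 5.4]{BSY}, \cite[Conjecture 1.1]{AMS}. By Theorem \ref{B}, the axioms alone cannot give this equality. We prove it by a different method.

\begin{thm}[Hodge Index Theorem for $L$-Classes]\label{C}
For every compact pure-dimensional complex algebraic variety $X$,
\[ L_*(X)=IT_{1*}(X)\in H_*(X;\Q). \]
\end{thm}

The conjecture was known for rational homology manifolds by work of Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{FP,FPS}. Banagl, Sch\"urmann and Wrazidlo \cite{BSW} deduced it for Schubert varieties in Grassmannians from the uniqueness theorem of \cite{BW}. Aligholi, Maxim and Sch\"urmann \cite{AMS} added toric, Schubert and Richardson varieties, simply connected projective spherical varieties, and varieties of dimension at most three. They also treated variations of Hodge structure without singularities on smooth compact varieties. For secant varieties, quotients and symmetric products, see \cite{CDOR,Al1,Al2}. We prove the corresponding identity for all mixed Hodge modules (Theorem \ref{MHM}), which answers the question left open in the main diagram of \cite{AMS}. The integral $K$-theoretic refinement proposed in \cite{Al1} is not addressed here.

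The functoriality theorem of \cite{FPS} reduces Theorem \ref{C} to variations of Hodge structure on the complement of a normal crossing divisor. Our main new tool is a topological signature formula for local systems on such complements (Theorem \ref{sig}). It extends the formula of Atiyah and Meyer \cite{At,Me}; for the case of curves, compare \cite{KPW}. Following Lusztig \cite{Lu}, we realize the signature as the index of a perturbed signature operator.

Sections \ref{s2} and \ref{s3} contain the proof of Theorem \ref{A}. Sections \ref{s4} to \ref{s6}, which are independent of them, contain the proof of Theorem \ref{C}. Theorem \ref{B} is proved in Section \ref{s7}.

\textbf{Notation.}
Homology and cohomology have rational coefficients unless a local system is specified. We write $\ch_{(2)}=\sum_j2^j\ch_j$. Hermitian forms are nondegenerate, antilinear in the second variable, and possibly indefinite. For a vector bundle $E$ with a Hermitian form, we put $[E]=[E^+]-[E^-]$ in topological $K$-theory, where $E=E^+\oplus E^-$ is an orthogonal splitting into positive and negative definite subbundles.

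\section{Gysin Coherent Characteristic Classes}\label{s2}

We recall the setting of \cite[Section 6]{BW}, in which varieties are pure-dimensional and quasiprojective. Let $\X$ be a family of inclusions of compact irreducible subvarieties in smooth varieties. We assume that $\X$ contains the Schubert subvarieties of Grassmannians and is stable under products, isomorphisms, and closed embeddings of the smooth ambient variety.

A notion of $\X$-\emph{transversality} is a symmetric relation on closed irreducible subvarieties of smooth varieties with three properties. It implies that the intersection is proper. It passes to open subsets meeting both subvarieties. Finally, for $X,X'\subset G_k(\C^n)$ in $\X$, it holds between $X$ and $gX'$ for all $g$ in a dense open subset of $GL_n(\C)$.

\begin{defn}\label{def}
A \emph{Gysin coherent characteristic class with respect to $\X$} consists of the following data. To each closed embedding $f\colon M\to W$ of smooth varieties it assigns $\cl^*(f)=1+\dots\in H^*(M)$. To each compact subvariety $i\colon X\to W$ it assigns $\cl_*(i)\in H_*(W)$, with top term $[X]$. The axioms are:
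\begin{enumerate}
\item $\cl_*(i\times i')=\cl_*(i)\times\cl_*(i')$.
\item $\cl^*$ and $\cl_*$ are invariant under isomorphisms of pairs.
\item $f_*\cl_*(X\subset M)=\cl_*(X\subset W)$ whenever $X\subset M$.
\item For some notion of $\X$-transversality, $f^!\cl_*(i)=\cl^*(f)\cap\cl_*(M\cap X\subset M)$ whenever $i\in\X$, and $M$ is irreducible and transverse to $X$.
\end{enumerate}
If $\X$ is not mentioned, it is the family of all compact irreducible subvarieties.
\end{defn}

We prove Theorem \ref{A} for arbitrary $\X$ and all $i\in\X$, so that it also contains \cite[Theorem 6.4]{BW}. Fix $\cl$ and $\tcl$ with the same genus, and put $\delta(i)=\cl_*(i)-\tcl_*(i)$. Since two dense open sets meet, general translates are transverse for both classes at once.

Let $\zeta_f=f_*(\cl^*(f)^{-1})\in H^*(W)$, and define $\tilde\zeta_f$ likewise. The lowest term of either class is the class of $M$. In the situation of axiom (4), we have
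\begin{equation}\label{test}
\zeta_f\cap\cl_*(i)=\cl_*(M\cap X\subset W),\qquad
\langle\zeta_f,\cl_*(i)\rangle=\langle\tilde\zeta_f,\tcl_*(i)\rangle .
\end{equation}

\begin{lemma}\label{proj}
We have $\delta(X\subset W)=0$ whenever $X$ is a product of projective spaces.
\end{lemma}

\begin{proof}
By axioms (1) to (3), it suffices to treat $\PP^d\subset\PP^d$. We use induction on $d$. The cases $d\le1$ follow from the normalization and the genus.

Let $d\ge2$, and let $f$ be a hyperplane in $\PP^{2d}$. By axiom (2), the classes $\zeta_f$ and $\tilde\zeta_f$ do not depend on the hyperplane. By induction, $\cl_*$ and $\tcl_*$ agree on the linear subspaces $\PP^e$ with $e<d$, and on the Segre variety $\PP^{d-1}\times\PP^1\subset\PP^{2d}$. These $d+1$ classes span $H_{\le2d}(\PP^{2d})$. So \eqref{test} shows that $\zeta_f=\tilde\zeta_f$ in degrees $\le2d$. Applying \eqref{test} again gives
\[ \zeta_f\cap\delta(\PP^d\subset\PP^{2d})=\delta(\PP^{d-1}\subset\PP^{2d})=0 . \]
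Thus $\delta(\PP^d\subset\PP^{2d})$ lies in degree zero, where it vanishes because the genera agree. Since $H_*(\PP^d)$ injects into $H_*(\PP^{2d})$, we are done.
\end{proof}

The next lemma uses the device of \cite{BW} of cutting a Segre product with a Schubert variety. Let $\mathcal Q$ be the universal quotient bundle on $G=G_k(\C^n)$.

\begin{lemma}\label{grass}
For $1\le j\le n-k$ there is a class $\xi_j\in H^*(G)$ with lowest term $c_j(\mathcal Q)$ such that $\langle\xi_j,\delta(i)\rangle=0$ for all $i\colon X\to G$ in $\X$ with $\dim X\le n-k$.
\end{lemma}

\begin{proof}
Put $a=n-k-j+1$ and $P=\PP(\C^a)$. Embed $G\times P$ in $G'=G_{k+1}(\C^n\oplus\C^a)$ by direct sum. For an $a$-dimensional subspace $\Lambda$, let
\[ W_\Lambda=\{Q\in G' : \dim(Q\cap\Lambda)\le1\},\qquad M_\Lambda=\{Q\in G' : \dim(Q\cap\Lambda)=1\}. \]
Then $M_\Lambda$ is smooth and irreducible. It is the intersection of the open set $W_\Lambda$ with a special Schubert variety of codimension $n-k$.

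A general $\Lambda$ is the graph of a map $\C^a\to\C^n$, and for such $\Lambda$ we have $G\times P\subset W_\Lambda$. The connected group of shears acts transitively on the set of graphs. By axiom (2) and homotopy invariance, the restriction $\zeta$ of $\zeta_{M_\Lambda\subset W_\Lambda}$ to $G\times P$ is therefore independent of the graph $\Lambda$. Its lowest term is the part of degree $2(n-k)$ of $c(\mathcal Q)(1-h)^{-1}$, where $h$ is the hyperplane class of $P$. Hence the slant product $\xi_j=\zeta/\cl_*(P\subset P)$ has lowest term $c_j(\mathcal Q)$. Define $\tilde\xi_j$ in the same way. Applying \eqref{test} to $X\times P\subset W_\Lambda$ for general $\Lambda$, we obtain
\begin{equation}\label{xi}
\langle\xi_j,\cl_*(i)\rangle=\langle\tilde\xi_j,\tcl_*(i)\rangle
\end{equation}
for all $i\colon X\to G$ in $\X$.

In degrees $\le2(n-k)$, the ring $H^*(G)$ agrees with the ring of symmetric polynomials in the $k$ Chern roots of the tautological subbundle. So $H_{\le2(n-k)}(G)$ is spanned by the products $\PP^{a_1}\times\dots\times\PP^{a_k}\subset G$ with $\sum a_l\le n-k$. By Lemma \ref{proj} and \eqref{xi}, it follows that $\xi_j=\tilde\xi_j$ in these degrees. Now \eqref{xi} is the assertion.
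\end{proof}

\section{Proof of Theorem \ref{A}}\label{s3}

By axioms (1) and (2), the class $\cl_*(i)\times\cl_*(i)$ is invariant under the interchange of factors. If $o$ is the odd part of $\cl_*(i)$, this gives $o\times o=-o\times o$, so $o=0$. The same holds for $\tcl$.

We show by descending induction on $j$ that $\delta(i)$ is annihilated by the algebraic classes of codimension $j$. This is clear for $j>\dim W$, and for $j=0$ it is the hypothesis on the genus. Let $1\le j\le\dim W$.

Let $\mathcal E$ be a vector bundle of rank $k$ on $W$ that has been twisted by a large power of an ample line bundle. Its sections give a closed embedding $e\colon W\to G_k(\C^n)$, and we may take $n\ge k+\dim W$. We have
\[ e^*c(\mathcal Q)=s(\mathcal E):=\exp\Big(\sum_{l\ge1}(l-1)!\,\ch_l(\mathcal E)\Big). \]
The higher terms of $e^*\xi_j$ are algebraic of codimension greater than $j$. Thus Lemma \ref{grass}, axiom (3) and the induction hypothesis give $\langle s_j(\mathcal E),\delta(i)\rangle=0$.

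The same applies to $\mathcal E^{\oplus m}$ for every $m\ge1$. The class $s_j(\mathcal E^{\oplus m})$ is a polynomial in $m$ with linear coefficient $(j-1)!\,\ch_j(\mathcal E)$. Hence $\ch_j(\mathcal E)$ annihilates $\delta(i)$. Such bundles $\mathcal E$ span the rational Grothendieck group of $W$, and the Chern character maps this group onto the algebraic classes. This proves Theorem \ref{A}.\qed

\section{A Signature Formula for Normal Crossings}\label{s4}

Let $N$ be a closed oriented smooth manifold of dimension $2n$. Let $D_j\subset N$ be finitely many closed submanifolds of codimension two in general position, with complex structures on their normal bundles. We put
\[ D_I=\bigcap_{j\in I}D_j,\qquad D_I^\circ=D_I\setminus\bigcup_{j\notin I}D_j,\qquad D_\varnothing=N,\qquad U=D_\varnothing^\circ . \]
A local equation $z_j$ of $D_j$ is required to have a complex linear normal derivative, and we write $\vartheta_j=\arg z_j$.

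Let $V$ be a complex local system on $U$ with a flat Hermitian form $S$. We assume that the eigenvalues of the local monodromies have modulus one. Near $D_j$, the local monodromy is $e^{-2\pi iA_j}$ for a unique flat endomorphism $A_j$ with eigenvalues in $[0,1)$. The $A_j$ commute, and they are self-adjoint for $S$ by uniqueness.

For multivalued flat sections $v$, the sections $\exp(i\sum\vartheta_jA_j)v$ are single-valued. Taking them as local frames defines an extension of $V$ to a vector bundle $E$ on $N$. In these frames $S$ and the $A_j$ are constant. As a continuous Hermitian bundle, $E$ does not depend on the local equations. With $A_I=\prod_{j\in I}A_j$, we define Hermitian bundles on $D_I$ by
\[ E_I=A_IE|_{D_I},\qquad S_I(A_Ia,A_Ib)=S(A_Ia,b). \]
All of this commutes with restriction to transverse submanifolds.

The middle perversity intersection cohomology $IH^*(N;V)$ carries a duality pairing $\langle-,-\rangle$ extending $\int S(a\wedge b)$. Let $\sigma(N;V)$ be the signature of the Hermitian form $i^{n^2}\langle-,-\rangle$ on $IH^n(N;V)$.

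\begin{thm}\label{sig}
We have
\[ \sigma(N;V)=\sum_I\big\langle\ch_{(2)}[E_I]\cup L^*(D_I),[D_I]\big\rangle . \]
\end{thm}

We will compute $IH^*(N;V)$ by a complex of smooth forms on the closed manifolds $D_I$. Its differential is a bounded perturbation of a direct sum of connections.

\subsection{A Model on the Disc}

Let $(H_0,S_0)$ and $(H_1,S_1)$ be Hermitian vector spaces, and let $u\colon H_0\to H_1$ and $v\colon H_1\to H_0$ be adjoint maps. Write $A$ for both $vu$ and $uv$, and assume that its eigenvalues lie in $[0,1)$.

Let $\Delta\subset\C$ be a disc about $0$ of radius greater than one, with polar coordinates $x=|z|^2$ and $\vartheta$. Let $\iota$ and $\mathcal L$ be contraction and Lie derivative along $\partial/\partial\vartheta$. We put $\Lambda=\mathcal L+iA$ and
\[ \mathcal M=\big(\Omega^*(\Delta)\otimes H_0\big)\oplus H_1\eta,\qquad\deg\eta=1 . \]
The two summands are declared orthogonal, with pairings $\int S_0(a\wedge b)$ and $-2\pi i\,S_1$. An odd operator $T$ is \emph{skew} if $\langle Ta,b\rangle+(-1)^{|a|}\langle a,Tb\rangle=0$ for compactly supported $a,b$.

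Fix a smooth function $\chi(x)$ with values in $[0,1]$, equal to $1$ near $0$ and supported in $[0,1)$. Put $\rho=1-\chi^2$. We let $d$, $\iota$, $\mathcal L$ and $\rho$ act by zero on $H_1\eta$.

\begin{lemma}\label{disc}
There are skew operators
\[ \partial=d+i\rho A\,d\vartheta+R,\qquad \jmath=\iota+R' \]
on $\mathcal M$, of degrees $1$ and $-1$, which commute with rotations and have the following properties.
\begin{enumerate}
\item[(a)] $\partial^2=0$, $\jmath^2=0$ and $\partial\jmath+\jmath\partial=\Lambda$.
\item[(b)] $R$ and $R'$ depend only on the restriction to the unit disc, and their values are supported there. They are bounded on the Sobolev spaces of all orders $s=0,1,2,\dots$.
\item[(c)] $(\mathcal M,\partial)$ is homotopy equivalent to $u\colon H_0\to H_1$, placed in degrees $0,1$. With compact supports, it is homotopy equivalent to $v\colon H_1\to H_0$, placed in degrees $1,2$.
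\end{enumerate}
All these operators and homotopies are finite sums of continuous scalar operators tensored with words in $u$ and $v$.
\end{lemma}

\begin{proof}
We decompose $\mathcal M$ into the Fourier modes $\mathcal L=im$.

\emph{The modes $m\ne0$.} The endomorphism $(m+A)(m+\rho A)^{-1}$ has positive eigenvalues. Its square root $G=G_m(x)$ is a self-adjoint polynomial in $A$, and $G=1$ where $\rho=1$. For forms $a,b$ not involving $d\vartheta$, let
\[ \Phi(a+d\vartheta\wedge b)=G^{-1}a+d\vartheta\wedge Gb . \]
This map preserves the pairing. Off the origin, we put
\[ \partial=\Phi^{-1}(d+iA\,d\vartheta)\Phi,\qquad \jmath=\Phi^{-1}\iota\Phi=G^2\iota . \]
Then (a) holds by Cartan's formula. Since $G^{-2}(m+A)=m+\rho A$, the remainder $R$ is multiplication by $\mp G^{-1}dG$, which is supported in an annulus. Thus both operators extend over the origin and are skew. The functions $G_m^{\pm1}$ are constant near $0$, and all their derivatives are bounded uniformly in $m$. This gives (b). The operator $\jmath\Lambda^{-1}$ contracts the sum of these modes, with or without compact supports.

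\emph{The mode $m=0$.} We write elements of degrees $0$, $1$ and $2$ as
\[ f,\qquad(\alpha,g,\beta)=\alpha\,dx+g\,d\vartheta+\beta\eta,\qquad h=h\,dx\wedge d\vartheta . \]
Here $f,\alpha,g,h$ are smooth functions of $x\ge0$, and $g(0)=0$. Put $Pf=\int_0^xf$, $Qf=\int_x^\infty f$ and $\int f=Pf+Qf$. With the abbreviation $w=v\beta-AQ(\chi\alpha)$, we define
\begin{align*}
\partial f&=\big(f',\ iA(\rho f+\chi P(\chi'f)),\ -u\textstyle\int\chi'f\big),&
\partial(\alpha,g,\beta)&=g'-iA\rho\alpha+i\chi'w,\\
\jmath h&=\big(-h,\ iA\chi P(\chi h),\ -u\textstyle\int\chi h\big),&
\jmath(\alpha,g,\beta)&=g+i\chi w .
\end{align*}

We verify (a). For the triple $\partial f$, integration by parts gives $w=A(\chi f-P(\chi'f))$. Hence $\partial^2f=0$ and $\jmath\partial f=iAf$. For the triple $\jmath h$, we have $w=-AP(\chi h)$. Hence $\jmath^2h=0$ and $\partial\jmath h=iAh$. For a general triple, put $f=\jmath(\alpha,g,\beta)$ and $h=\partial(\alpha,g,\beta)$. Since $w'=A\chi\alpha$, we get
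\[ f'-h=iA\alpha,\qquad \chi'f+\chi h=(\chi f-iw)' . \]
The function $\chi f-iw$ vanishes at $0$ and equals $-iv\beta$ for $x\ge1$. Therefore $\partial f+\jmath h=iA(\alpha,g,\beta)$.

Skewness follows from Stokes' theorem, the adjointness of $u$ and $v$, and the identities
\begin{align*}
\textstyle\int S_0(\chi P(\chi'f),\alpha)&=\textstyle\int S_0(f,\chi'Q(\chi\alpha)),\\
\textstyle\int S_0(\chi Q(\chi\alpha),h)&=\textstyle\int S_0(\alpha,\chi P(\chi h)),
\end{align*}
which hold by Fubini's theorem. The factor $-2\pi i$ in the pairing is the one that makes the terms involving $\beta$ cancel.

In (b), only two terms need attention at the origin: $\alpha\,dx\mapsto Q(\chi\alpha)$ and $h\mapsto P(\chi h)\,d\vartheta$. The component $\alpha\,dx$ of a $1$-form is its average over $O(2)$, so it depends boundedly on the form. The $L^2$-norms of $f,\alpha,g,h$ have the weights $1,x,x^{-1},1$ with respect to $dx$. Both maps are therefore $L^2$-bounded on the unit disc, because $\int_0^1\int_x^1y^{-1}\,dy\,dx<\infty$. Their values are coclosed, with differentials $-\chi\alpha\,dx$ and $\chi h\,dx\wedge d\vartheta$. Elliptic regularity gives the higher bounds.

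It remains to prove (c) for this mode. The terms $g$ and $h$ form the contractible subcomplex $g\mapsto g'$. In the quotient, the constants and $H_1\eta$ form the subcomplex $u\colon H_0\to H_1$, and the remaining quotient $f\mapsto f'$ is contractible.

With compact supports, the terms $g,\beta,h$ form a subcomplex with contractible quotient $f\mapsto f'$. It maps onto $-iv\colon H_1\to H_0$ by $(g,\beta)\mapsto\beta$ and $h\mapsto\int h$, and the kernel is contractible. All these sequences split continuously as sequences of graded spaces. So they yield homotopy equivalences of the stated form.
\end{proof}

\subsection{The Global Complex}

We choose compatible tubular neighborhoods $T_j=\{x_j<4\}$ of the $D_j$. Here $x_j$ is the squared norm in the normal line bundle, on which we choose a unitary connection form $\theta_j$. Compatibility means that each $\bigcap_{j\in J}T_j$ is the product of the disc bundles over $D_J$, with the projection, circle action, $x_j$ and $\theta_j$ of $T_j$ coming from the $j$-th factor. Such systems are obtained in the usual way, by descending induction on $|J|$ (compare \cite[Section 2]{TMZ}). We write $\kappa_j=d\theta_j$ and $\rho_j=\rho(x_j)$.

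If $\nabla^V$ is the flat connection, then
\[ \nabla=\nabla^V-i\sum_j(1-\rho_j)A_j\theta_j \]
extends to a smooth connection on $E$. It preserves $S$ and the $A_j$, so it induces a connection on each $E_I$ preserving $S_I$. With anticommuting symbols $\eta_j$ of degree one, we put
\[ \cC=\bigoplus_I\Omega^*(D_I;E_I)\,\eta_I . \]
The summands are declared orthogonal, and for $q=|I|$ we set
\begin{equation}\label{pair}
\langle a\eta_I,b\eta_I\rangle=(-1)^{q|b|+q(q-1)/2}(-2\pi i)^q\int_{D_I}S_I(a\wedge b).
\end{equation}

For $j\notin I$, let $u_j\colon E_I|_{D_{I\cup j}}\to E_{I\cup j}$ be given by $A_j$, and let $v_j$ be the inclusion in the opposite direction. These maps are adjoint, and maps with different indices commute. Apply Lemma \ref{disc} to $(u_j,v_j)$ on the fibers of $T_j\to D_j$, using $\theta_j$ to split forms into horizontal and vertical parts and using the Koszul sign rule. We obtain operators $R_j,R_j'$ on $\cC$, and we define
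\[ d_\cC=\nabla+\sum_j(R_j+\kappa_jR_j'). \]
Locally, \eqref{pair} is the graded tensor product of the pairings on the discs with integration over the base. Hence $d_\cC$ and $\nabla$ are both skew. Their difference is bounded on all the Sobolev spaces.

\begin{prop}\label{IC}
We have $d_\cC^2=0$. The cohomology of $(\cC,d_\cC)$ with the pairing \eqref{pair} is $IH^*(N;V)$ with its duality pairing.
\end{prop}

\begin{proof}
The manifold $N$ is covered by sets $B\times\Delta^J$, where $B\subset D_J$ is a ball on which $x_k>1$ for all $k\notin J$. Trivialize the normal bundles over $B$, so that $\theta_j=d\vartheta_j+a_j$ with $a_j\in\Omega^1(B)$. Use the frames of $E$ described above, and identify $d\vartheta_j$ on the $j$-th disc with $\theta_j$. Then
\[ \nabla=d_B+\sum_{j\in J}\big(d_j+i\rho_jA_j\,d\vartheta_j-a_j\Lambda_j+\kappa_j\iota_j\big). \]
Operators with different indices commute in the graded sense. Putting $Y=\sum a_j\jmath_j$, we obtain from Lemma \ref{disc}(a) that
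\begin{equation}\label{conj}
d_\cC=d_B+\sum_{j\in J}(\partial_j-a_j\Lambda_j+\kappa_j\jmath_j)=e^{-Y}\Big(d_B+\sum_{j\in J}\partial_j\Big)e^{Y}.
\end{equation}
(This conjugation is familiar from equivariant cohomology \cite{Ka}.) In particular, $d_\cC^2=0$.

Let $c_j\colon N\to N$ multiply the fiber coordinate of $T_j$ by $\phi(x_j)$. Here $\phi$ is smooth and nondecreasing, vanishes exactly on $[0,1]$, and equals $1$ on $[3,4)$. Let $c$ be the composition of the commuting maps $c_j$. By Lemma \ref{disc}(b), restricting forms to $c^{-1}(O)$, for $O\subset N$ open, turns $\cC$ into a complex of sheaves on $N$.

A form $c^*\varphi$ is pulled back from $D_j$ on $\{x_j\le1\}$. So it commutes with $R_j$ and $R_j'$ in the graded sense. Thus $\cC$ is a differential graded module over $\Omega_N^*$ via $c^*$, and in particular its terms are fine. Over $U$ it is a de Rham resolution of $V$, because $c$ restricts to a diffeomorphism $\{\text{all }x_j>1\}\to U$ isotopic to the inclusion.

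A point of $D_J^\circ$ has a basis of neighborhoods $O$ with $c^{-1}(O)=B\times\Delta^J$. Let $H$ be the fiber of $E$ at this point. We apply \eqref{conj}, the Poincar\'e lemma on $B$, and Lemma \ref{disc}(c) one variable at a time. This gives two descriptions:
\begin{itemize}
\item $H^*(O;\cC)$ is the cohomology of the Koszul complex of the $u_j$, with $A_IH$ in degree $|I|$ for $I\subset J$.
\item $H_c^*(O;\cC)$ is the cohomology of the Koszul complex of the $v_j$, with $A_IH$ in degree $2n-|I|$ for $I\subset J$.
\end{itemize}
The first description is compatible with shrinking $O$ around any of its points in $D_J^\circ$. Hence $\cC$ is constructible. Let $J\neq\varnothing$. Since the $u_j$ are surjective, the stalk cohomology vanishes in degrees $\ge|J|$. Since the $v_j$ are injective, the costalk cohomology vanishes in degrees $\le2n-|J|$. These conditions characterize the intersection complex of $V$ \cite{GM}.

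Finally, $(a,b)\mapsto(\varphi\mapsto\langle c^*\varphi\cdot a,b\rangle)$ is a sesquilinear pairing of $\cC$ into the complex of currents on $N$. It is a chain map because $d_\cC$ is skew. Over $U$ it induces $S$. A morphism between intersection complexes is determined by its restriction to $U$. So this pairing is the canonical duality, and evaluating it on $\varphi=1$ gives \eqref{pair}.
\end{proof}

\subsection{Proof of Theorem \ref{sig}}

For $a\in\cC$ of degree $k$, put $h(a,b)=i^{k(k-1)+n}\langle a,b\rangle$. This form is Hermitian, and it equals $i^{n^2}\langle-,-\rangle$ in degree $n$. Skewness becomes $h(d_\cC a,b)=-h(a,d_\cC b)$, and likewise for $\nabla$.

Let $h_I$ be the form defined in the same way on $\Omega^*(D_I;E_I)$, using the pairing $\int S_I(a\wedge b)$ and the half-dimension $n-q$. Let $a,b$ have complementary degrees on $D_I$, with $|a|=k$. Then \eqref{pair} gives
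\[ h(a\eta_I,b\eta_I)=i^{2kq+q^2}(-1)^{kq+q(q-1)/2}(-2\pi i)^q\,h_I(a,b)=(2\pi)^q\,h_I(a,b). \]
Choose Riemannian metrics on the $D_I$ and splittings $E_I=E_I^+\oplus E_I^-$. Then $h(a,b)=(a,\tau b)$ for a positive definite $L^2$-product on $\cC$. Here $\tau$ is the usual involution of the signature complex of $D_I$, tensored with $\pm1$ on $E_I^\pm$.

It follows that $d_\cC^*=-\tau d_\cC\tau$ and $\nabla^*=-\tau\nabla\tau$. So the operators
\[ \mathcal D=d_\cC+d_\cC^*,\qquad \mathcal D_0=\nabla+\nabla^* \]
anticommute with $\tau$. The operator $\mathcal D_0$ is elliptic of first order, and $\mathcal D-\mathcal D_0$ is bounded on all the Sobolev spaces. Hence $\mathcal D$ is self-adjoint with compact resolvent and satisfies elliptic regularity. Moreover, $\mathcal D$ and $\mathcal D_0$ have the same index with respect to the grading $\tau$.

The Hodge decomposition identifies $\ker\mathcal D$ with $H^*(\cC)$. So the index of $\mathcal D$ is the signature of $h$ on $H^*(\cC)$. By Proposition \ref{IC}, this is $\sigma(N;V)$.

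On the $I$-th summand, $\mathcal D_0$ has the symbol of the signature operator of $D_I$ twisted by the graded bundle $E_I^+\oplus E_I^-$. By the Atiyah-Singer theorem \cite{AS}, its index there is $\langle\ch_{(2)}[E_I]\cup L^*(D_I),[D_I]\rangle$. Summing over $I$ proves Theorem \ref{sig}.\qed

\section{Degenerating Variations of Hodge Structure}\label{s5}

Let $Z$ be a connected smooth projective variety of dimension $n$, with a simple normal crossing divisor $D=\bigcup D_j$. Let $V$ be a polarized rational variation of Hodge structure of weight $w$ on $U=Z\setminus D$, with quasi-unipotent local monodromies. We normalize the associated Hermitian form $S$ so that $(-1)^pS>0$ on $V^{p,w-p}$. The notation of Section \ref{s4} applies with $N=Z$.

Write $z^A=\prod z_j^{A_j}$. The sections $z^Av$, for multivalued flat $v$, generate the Deligne extension $\overline V$. By \cite{Sch}, the Hodge filtration extends to a filtration of $\overline V$ by subbundles. We put
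\[ [V]_F=\sum_p(-1)^p[\Gr_F^p\overline V]. \]
A Tate twist changes the sign of this class.

\subsection{Signature Bundles and Hodge Bundles}

\begin{prop}\label{KF}
We have $[E]=[V]_F$ in the topological $K$-theory of $Z$.
\end{prop}

\begin{proof}
Choose Hermitian metrics on the line bundles $\mathcal O(D_j)$, with canonical sections $s_j$. For small $\epsilon>0$, put $t_j=\max(1,\epsilon/\|s_j\|)$. The automorphism $\prod t_j^{A_j}$ of the bundle $V$ sends $z^Av$ to $r^A\exp(i\sum\vartheta_jA_j)v$, where $r_j=t_j|z_j|$ is continuous and positive across $D$. So it extends to a continuous isomorphism $\overline V\cong E$.

We claim that, for small $\epsilon$, the image of $F$ is polarized by $S$ at every point of $Z$. This means that $S$ is nondegenerate on each $F^p$ and that $(-1)^pS>0$ on $F^p\cap(F^{p+1})^\perp$. The claim gives an orthogonal splitting of $E$ into definite subbundles isomorphic to the $\Gr^p_F\overline V$, and hence the proposition.

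By compactness, we may work near the origin of one coordinate chart. Write the period map as $z^A\Psi(z)$, with $\Psi$ single-valued. In the frames of $E$, the form $S$ is constant and the flag in question is $r^A\Psi(z)$.

Let $A_j=A_j^s+A_j^n$ be the Jordan decomposition, and let $m$ be a common denominator of the eigenvalues. By the nilpotent orbit theorem \cite[Section 4]{Sch}, the map $z^{A^s}\Psi(z)$ extends holomorphically over the origin as a function of the $z_j^{1/m}$ and the remaining coordinates. Its value $F_\infty$ at the origin is stable under the $A_j^s$.

Split $F_\infty$ by a grading that is stable under the $A_j^s$. Let $\mathfrak n$ be the Lie algebra of endomorphisms that strictly lower this grading. Near the origin, we can then write
\[ \Psi(z)=\exp\Big(\sum_\lambda\gamma_\lambda(z)\Big)F_\infty . \]
Here $\gamma_\lambda$ takes values in the joint $\lambda$-eigenspace of the $\operatorname{ad}A_j^s$ on $\mathfrak n$, and $z^\lambda\gamma_\lambda$ is bounded. We have $\lambda_j\in\frac1m\mathbb Z$ and $|\lambda_j|<1$. Thus $\gamma_\lambda$ is holomorphic, and it is divisible by $z_j$ whenever $\lambda_j<0$. Moreover,
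\[ r^A\Psi(z)=r^{A^n}\exp(\Gamma_r(z))F_\infty,\qquad\Gamma_r(z)=\sum_\lambda r^\lambda\gamma_\lambda(z). \]

Fix $z$, and let $J$ be the set of $j$ with $\|s_j(z)\|<\epsilon$. Define $z'\in U$ by replacing $z_j$ with $r_j$ for $j\in J$. Then $|z_j|\le r_j=|z'_j|$ and $r_j\ge\epsilon/C$ for all $j$, and $r_j\le C\epsilon$ for $j\in J$. Here $C$ is independent of $z$ and $\epsilon$.

By the divisibility just noted, $\Gamma_r(z)$ and $\Gamma_r(z')$ are bounded. A term with $\lambda_j\ne0$ for some $j\in J$ is $O(\epsilon^{1/m})$ in both sums. Every other term changes by $O(\epsilon)$ from $z$ to $z'$. Since $r^{\pm A^n}$ is polynomial in the $\log r_j$, we conclude that
\[ r^A\Psi(z)=g\cdot r^A\Psi(z'),\qquad\|g-1\|=O(\epsilon^{1/m}|\log\epsilon|^b), \]
for a fixed norm and some constant $b$.

Up to a bounded isometry of $S$, the flag $r^A\Psi(z')$ is the Hodge filtration at $z'$, so it is polarized. The point $z'$ lies at Poincar\'e distance $O(\log|\log\epsilon|)$ from a base point. By the distance decreasing property of period maps \cite[Section 3]{Sch}, the Hodge norm of this flag differs from the fixed norm by at most a power of $|\log\epsilon|$. So $g$ tends to $1$ uniformly in that Hodge norm as $\epsilon\to0$. Being polarized is an open condition, and the isometry group of $S$ acts transitively on polarized flags with given Hodge numbers. The claim follows.
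\end{proof}

\subsection{The Hirzebruch Class of the Intersection Complex}

Let $\mathcal I(V)$ be the intersection Hodge module of $V$, shifted so that it restricts to $V$ in degree zero. Let $j_J\colon D_J^\circ\to Z$ be the inclusion. The transformation $MHT_{1*}$ of \cite{BSY} is the Baum-Fulton-MacPherson Todd class of $MHC_1$, rescaled by $2^{-k}$ on $H_{2k}$. We use three known results.

\smallskip
\noindent\textbf{(H1)} We have
\[ MHC_y(j_{\varnothing*}V)=\sum_p(-y)^p[\Gr_F^p\overline V]\cdot\lambda_y\Omega^1_Z(\log D); \]
see \cite[3.11]{Sa} and \cite[Example 5.8]{Sc1}. The residue filtration gives $\lambda_y\Omega_Z^1(\log D)=\sum_Iy^{|I|}\lambda_y\Omega^1_{D_I}$. Hence, omitting pushforwards to $Z$,
\begin{equation}\label{jstar}
MHT_{1*}(j_{\varnothing*}V)=\sum_I\ch_{(2)}[V]_F\cap L_*(D_I).
\end{equation}

\smallskip
\noindent\textbf{(H2)} Choose equations for the $D_j$, $j\in J$, on a Zariski open set. Let $H$ be the part of the limit mixed Hodge structure along $D_J^\circ$ on which these $A_j$ are nilpotent. For $K\subset J$, the image $A_KH$ is a mixed Hodge substructure of $H$. The complex $j_J^!\mathcal I(V)$ is the Koszul complex of the inclusions, with $(A_KH)(-|J|)$ in degree $2|J|-|K|$. See \cite[Section 3]{Sa}; the topological statement is in \cite{CKS,KK}.

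\smallskip
\noindent\textbf{(H3)} Let $A=\sum_{j\in J}A_j$. Let $W_\bullet$ be the monodromy filtration of $A$ on $A_KH$, centered at zero, and let $P_{K,l}\subset\Gr^W_l$ be the primitive part. Then $A_jW_l\subset W_{l-2}$, and $W_\bullet$ is the weight filtration up to a shift. The $P_{K,l}$ are variations of Hodge structure on $D_J^\circ$, with normalized Hermitian polarizations $(-1)^lS_K(-,A^l-)$. For $K=\varnothing$, see \cite{Sch,CK}. The general case is the descent lemma \cite[(1.16)]{CKS}, \cite{KK}.

\smallskip
The sign in (H3) can be read off as follows. For $K=\varnothing$, the leading term of $S(r^Aa,r^Aa)$ as $r\to0$ is $(2\log r)^lS(a,A^la)/l!$. Each factor of $A_K$ then lowers both $l$ and the Hodge index $p$ by one.

\begin{prop}\label{hodge}
We have
\[ MHT_{1*}(\mathcal I(V))=\sum_I\ch_{(2)}[E_I]\cap L_*(D_I). \]
\end{prop}

\begin{proof}
Put $G_J=\sum_{K\subset J}(-1)^{|J\setminus K|}[E_K]|_{D_J}$. By M\"obius inversion,
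\begin{equation}\label{moebius}
[E_I]=\sum_{J\subset I}G_J|_{D_I}.
\end{equation}
Decompose $E|_{D_J}$ orthogonally into the joint generalized eigenbundles of the $A_j$, $j\in J$. Suppose that $A_j$ has a positive eigenvalue on one of them. For $j\notin K$, the map $A_j^{1/2}$ is then an isometry between the corresponding parts of $E_K$ and $E_{K\cup j}$. So this eigenbundle contributes nothing to $G_J$. We may therefore replace $E_K|_{D_J}$ by its summand $E_K'$ on which all $A_j$, $j\in J$, are nilpotent.

The subbundle $W_{-1}\subset E'_K$ is isotropic, with orthogonal complement $W_0$. Hence $[E'_K]=[\Gr_0^W]$. The Lefschetz decomposition identifies $\Gr_0^W$ with the orthogonal sum of the primitive bundles of even index $l$, with the forms $S_K(-,A^l-)$.

The $A_j$ with $j\in J$ act trivially on $\Gr^W$. So the frames of $E$ exhibit the primitive bundle of index $l$ as the extension of the local system $P_{K,l}$ to $D_J$, in the sense of Section \ref{s4}. By (H3) and Proposition \ref{KF}, applied on $D_J$, we get
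\[ G_J=\sum_{K\subset J}(-1)^{|J\setminus K|}\sum_{l\text{ even}}[P_{K,l}]_F . \]

On the other hand, (H2) and (H3) give
\[ [j_J^!\mathcal I(V)]=\sum_{K\subset J}(-1)^{|K|}\sum_{l\ge0}\ \sum_{a=0}^l\,[P_{K,l}(a-|J|)] \]
in the Grothendieck group of admissible variations on $D_J^\circ$. This identity may be checked on a dense Zariski open set. Indeed, the group is free on the simple variations, and these remain simple and distinct under restriction.

Apply $[-]_F$ to the right hand side. The sum over $a$ cancels for odd $l$ and leaves one term for even $l$, so the result is $G_J$. By \eqref{jstar} on $D_J$, we obtain
\[ MHT_{1*}(j_{J*}j_J^!\mathcal I(V))=\sum_{I\supset J}\ch_{(2)}G_J\cap L_*(D_I). \]
Now sum over $J$, using $[\mathcal I(V)]=\sum_J[j_{J*}j_J^!\mathcal I(V)]$ and \eqref{moebius}.
\end{proof}

\section{The Goresky-MacPherson $L$-Class}\label{s6}

Let $X$ be a compact complex algebraic variety. Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{FPS} constructed a homomorphism $\Pol$ from $K_0(MHM(X))$ to the cobordism group of self-dual real complexes. It sends a pure module to its underlying complex with a polarization, up to a sign depending on the weight.

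We compose $\Pol$ with the Cappell-Shaneson $L$-class transformation \cite{CS}, in the normalization of \cite[Section 3.3]{AMS}; see also \cite{FPS2}. The composition $\mathbf L=L_*\circ\Pol$ has the following properties.
\begin{enumerate}
\item[(L1)] It commutes with pushforward under morphisms of compact varieties. For $X$ of pure dimension, $\mathbf L(IC^H_X[-\dim X])=L_*(X)$.
\item[(L2)] It is defined by the Thom-Pontrjagin construction. Let $Z,V$ be as in Section \ref{s5}. Let $N$ be a general fiber of a smooth map $\varphi\colon Z\times S^l\to S^{2k+l}$, with $l$ large, and let $\mu$ be the orientation class of the target. Then $\langle\varphi^*\mu,\mathbf L(\mathcal I(V))\times[S^l]\rangle$ is the signature of the real duality pairing on the middle intersection cohomology of $N$ with coefficients in $V$. This holds up to a sign determined by $n,w,k$, and skew-symmetric pairings contribute zero.
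\item[(L3)] It agrees with $MHT_{1*}$ on polarizable variations of Hodge structure on smooth compact varieties \cite[Section 4.3]{AMS}.
\end{enumerate}
We use (L3) only to fix the signs in (L2).

\begin{thm}\label{MHM}
For every compact complex algebraic variety $X$, we have $L_*\circ\Pol=MHT_{1*}$ on $K_0(MHM(X))$.
\end{thm}

\begin{proof}
Consider first $\mathcal I(V)$ on $Z$, as in Section \ref{s5}. A fiber $N$ as in (L2) has dimension $2(n-k)$, has trivial normal bundle, and is transverse to all $D_I\times S^l$. So the $L$-classes of the intersections are restrictions of the $L^*(D_I)$. Theorem \ref{sig} and Proposition \ref{hodge} give
\[ \sigma(N;V)=\langle\varphi^*\mu,MHT_{1*}(\mathcal I(V))\times[S^l]\rangle . \]
The Hermitian form defining $\sigma(N;V)$ is the sesquilinear extension of the real pairing in (L2), multiplied by a fourth root of unity depending only on $n-k$ and $w$. For large $l$, the classes $\varphi^*\mu$ span $H^{2k+l}(Z\times S^l)$.

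If $n-k+w$ is odd, the real pairing is skew-symmetric. Then $\sigma(N;V)=0$, and both $\mathbf L(\mathcal I(V))$ and $MHT_{1*}(\mathcal I(V))$ vanish in degree $2k$.

If $n-k+w$ is even, their components of degree $2k$ agree up to a sign $\varepsilon(n,w,k)$ that is independent of $Z$, $D$ and $V$. To determine it, let $C$ be a smooth projective curve carrying a polarized variation $V_1$ of weight one with $\deg F^1\ne0$. The Atiyah-Kodaira fibrations \cite{At} provide examples. On $C^n$, take the external product of $n-k$ copies of $V_1$ and $k$ constant sheaves, Tate twisted to weight $w$. By \eqref{jstar}, its class $MHT_{1*}$ is nonzero in degree $2k$. So (L3) forces $\varepsilon(n,w,k)=1$. This proves the theorem for $\mathcal I(V)$.

For general $X$, we use induction on the dimension of supports. The group $K_0(MHM(X))$ is generated by the intersection modules of polarizable variations $V$, with quasi-unipotent local monodromies, on smooth dense open subsets $U$ of irreducible closed subvarieties $Y\subset X$ \cite{Sa}.

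After shrinking $U$, Chow's lemma and resolution of singularities provide a morphism $f\colon Z\to Y$ that is an isomorphism over $U$. Here $Z$ is smooth and projective, and $Z\setminus U$ has simple normal crossings. The class of $f_*\mathcal I(V)$ differs from that of the correspondingly shifted intersection module on $Y$ by a class supported on $Y\setminus U$. Both transformations commute with $f_*$, so the induction is complete.
\end{proof}

By (L1) and the definition $IT_{1*}(X)=MHT_{1*}(IC_X^H[-\dim X])$, Theorem \ref{C} follows. In particular, $L_*(X)$ is always a rational combination of algebraic cycles.

\section{An Example: The Failure of Uniqueness}\label{s7}

We prove Theorem \ref{B}. Let $c_*$ be the Chern-Mather class or the $L$-class, and let $c^*$ be the corresponding class of vector bundles. We use the following properties of $c_*$ on compact pure-dimensional varieties:
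\begin{itemize}
\item It is multiplicative, and additive over irreducible components.
\item It satisfies the Gysin formula, with $\cl^*(f)=c^*(\nu_f)$, for smooth subvarieties transverse to a Whitney stratification. See \cite{Sc2} and \cite[Theorem 3.18]{Ba}, respectively.
\item It is algebraic. For the $L$-class, this is the only place where Theorem \ref{C} is used.
\end{itemize}

Assume (a), and put $c=\cl_*(i)$ and $\tilde c=\tcl_*(i)$. Let $\xi$ be an algebraic class on $(W\times\PP^2)^k$. Its slant product with $c^{\times(k-j)}$ is algebraic. So Theorem \ref{A} for $X^j$ gives
\[ \langle\xi,\tilde c^{\times j}\times c^{\times(k-j)}\rangle=\langle\xi,c^{\times k}\rangle , \]
and the same holds for any order of the factors. Expanding, we find $\langle\xi,(\tilde c-c)^{\times k}\rangle=0$. Thus the Poincar\'e dual of $\tilde c-c$ is null. So are its three K\"unneth components in $H^*(W)$, and (b) follows.

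For the converse, let $\omega\ne0$ be null. Its lowest homogeneous component is null as well, so we may assume $\omega\in H^{2p}(W)$, where necessarily $p\ge1$. We will encode the points of $W$ as moduli of singularities and use $\omega$ to modify $c_*$.

\subsection{A Family of Cones}

Put $n=\dim W$ and fix $m>2n+3$. Choose general sections $\lambda_j,\mu_j$, for $1\le j\le m$, of a very ample line bundle $\mathcal O(1)$ on $W$. Let $W^\circ\subset W$ be the open set where the equations $\mu_js=\lambda_jt$ define $m$ distinct lines in $\C^2$. For $a\in W^\circ$, let $K_a$ be the union of these lines.

The cones $K_a$ are pairwise linearly inequivalent. Indeed, the values of the sections at two distinct points can be prescribed independently, and equivalence imposes $m-3>2n$ conditions on them.

Call a reduced cone \emph{of type} $(a_1,\dots,a_k)$ if it is linearly isomorphic to the product of $K_{a_1}\times\dots\times K_{a_k}$ with a vector space.

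\begin{lemma}\label{cones}
The type of a cone is unique up to order. A product $K\times K'$ is of type $(a_1,\dots,a_k)$ if and only if $K$ and $K'$ are of types given by complementary subfamilies.
\end{lemma}

\begin{proof}
The vector space factor is the intersection of all irreducible components, so we may divide it out. The lines that occur as intersections of components of $\prod K_{a_l}$ are the $mk$ lines of the factors. Three of them are coplanar exactly when they belong to the same factor. This gives uniqueness.

In $K\times K'$, every intersection of components is a product. So each of these lines lies in the span of $K$ or in the span of $K'$. Since $m\ge3$, the same is true of each plane spanned by a $K_{a_l}$. The second assertion follows.
\end{proof}

For $X$ of pure dimension $d$, let $\Sigma_k(X)\subset X\times(W^\circ)^k$ be the set of $(x,a_1,\dots,a_k)$ such that the reduced tangent cone $C_xX$ is of type $(a_1,\dots,a_k)$. This set is constructible, and its projection to $X$ has finite fibers.

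Stratify $X$ so that it is normally flat along the strata. Then the tangent cone scheme at $x$ is invariant under translation by the tangent space of the stratum through $x$ \cite[Chapter II]{Hi}. Consequently, $\dim\Sigma_k(X)\le d-k$. Let $\Gamma_k(X)\subset X\times W^k$ be the union of the $(d-k)$-dimensional components of the closure of $\Sigma_k(X)$. Note that $\Gamma_0(X)=X$.

For compact $X$, with $\pi$ denoting the projection to $X$, we define
\[ \tilde c_*(X)=\sum_{k\ge0}\frac1{k!}\,\pi_*\big(\omega^{\times k}\cap c_*(\Gamma_k(X))\big). \]
We put $\tcl^*=\cl^*$ and $\tcl_*(i)=i_*\tilde c_*(X)$.

\begin{prop}
The pair $\tcl$ is Gysin coherent and has the same genus as $\cl$.
\end{prop}

\begin{proof}
The normalization and axioms (2) and (3) are clear. The terms with $k\ge1$ do not contribute to the genus, since $\omega$ is null and $c_*$ is algebraic.

We verify axiom (1). By Lemma \ref{cones}, $\Gamma_k(X\times X')$ is the union over $I\subset\{1,\dots,k\}$ of the products $\Gamma_{|I|}(X)\times\Gamma_{k-|I|}(X')$, with the factors of $W^k$ distributed according to $I$. Suppose that a component arises from two different subsets. By uniqueness of types, some coordinate $a_l$ of its first factor then equals a coordinate of its second factor. Hence $a_l$ is constant, and $\omega^{\times k}$ vanishes on this component. All other components arise exactly once, and the binomial formula gives multiplicativity.

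For axiom (4), consider for a subvariety $Z$ algebraic Whitney stratifications of the closures of all $\Sigma_k(Z)$. We require $\Sigma_k(Z)$ and $\Gamma_k(Z)$ to be unions of strata, and for $k=0$ we require normal flatness along the strata. Call $Z$ and $Z'$ transverse if such stratifications can be chosen so that all their strata map transversely to one another in the ambient variety. This relation implies properness and is local. By Kleiman's theorem, it holds for general translates.

Let $M$ be smooth of codimension $e$ and transverse to $X$, and let $y\in Y=M\cap X$. By the translation invariance above, the linear parts of the equations of $M$ form a regular sequence on the tangent cone scheme of $X$ at $y$. Hence $C_yY=C_yX\cap T_yM$ and $C_yX\cong C_yY\times\C^e$. Lemma \ref{cones} now gives $\Sigma_k(Y)=\Sigma_k(X)\cap(M\times W^k)$. By transversality,
\[ \Gamma_k(Y)=\Gamma_k(X)\cap(M\times W^k), \]
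and this intersection is Whitney transverse. The Gysin formula for $c_*(\Gamma_k(X))$, summed over $k$, is axiom (4).
\end{proof}

\subsection{A Variety on Which the Classes Differ}

Let $\nu$ be a general section of $\mathcal O(m)$. In coordinates $[s:t:u]$ on $\PP^2$, consider
\[ X=\Big\{u\prod_{j=1}^m(\mu_js-\lambda_jt)=\nu\,t^{m+1}\Big\}\subset W\times\PP^2 . \]
The equation is linear in $u$ with coprime coefficients, so $X$ is irreducible of dimension $n+1$. By Bertini's theorem, $X$ is smooth where $t\ne0$. Its section $\{t=0\}$ is given by $us^m\prod\mu_j=0$, which is generically reduced away from $s=0$. Thus $W\times\{[0:0:1]\}$ is the only component of the singular locus of codimension one.

At $(a,[0:0:1])$ with $a\in W^\circ$, the tangent cone of $X$ is $K_a\times\C^n$. So $\Gamma_1(X)$ is the diagonal copy of $W$.

Push $\tilde c_*(X)-c_*(X)$ forward to $W$. The term $k=1$ has top component $\omega\cap[W]\ne0$, of degree $2n-2p$. A term with $k\ge2$ lies in degrees at most $2(n+1-k)-2kp<2n-2p$. Hence $\tcl_*$ and $\cl_*$ differ on $X\subset W\times\PP^2$, and (b) fails.

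Finally, let $W=C\times C$ for an elliptic curve $C$ without complex multiplication. Take $\omega=\alpha\times\alpha$ with $0\ne\alpha\in H^1(C)$. The Hodge group of $C$ is $SL(H^1(C))$, and it fixes all algebraic classes on powers of $C$. It contains an element that sends $\alpha$ to $2\alpha$, and this element multiplies $\omega^{\times k}$ by $4^k$. So $\omega$ is null, and Theorem \ref{B} is proved.\qed

\end{document}
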